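\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\def\b#1{\boldsymbol{#1}}
\def\dx{\,\mathrm dx}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\epsilon{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Applying a porous medium approach to the non-uniqueness of stationary Navier--Stokes flow past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the stationary Navier--Stokes equations outside a three-dimensional obstacle, with the no-slip condition, a uniform stream at infinity and no body force, can have several solutions. For every $N$ we construct a smooth obstacle, diffeomorphic to a ball, which has at least $N$ Leray solutions at the same Reynolds number. The obstacle can be given any finite group of symmetries fixing the direction of the stream, and one of its solutions has none of these symmetries. As in fluid topology optimization, we first relax the obstacle to a porous medium. We design the medium so that the drag of any outer flow drives a multistable flow in its interior. A solid obstacle is then recovered by a limit process.
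\end{abstract}

\section{Introduction}

The flow past a rigid body is one of the basic problems of fluid mechanics. Given a smooth compact obstacle $K\subset\R^3$ and a speed $U>0$, one looks for a solution of
\begin{equation}\label{e:NS}
\begin{gathered}
-\Delta\b u+\b u\cdot\nabla\b u+\nabla p=\b0,\quad\div\b u=0\quad\text{in }\R^3\setminus K,\\
\b u=\b0\text{ on }\partial K,\qquad\b u\to U\b e\text{ at infinity},
\end{gathered}
\end{equation}
where $\b e=(0,0,1)$ and the viscosity has been scaled to one. Leray \cite{leray} constructed a solution with finite Dirichlet integral for every $U$. For small $U$ the solution is unique, see \cite{finn} and \cite[Chapter X]{galdi}. For large $U$ uniqueness is expected to fail, and computations show that the axisymmetric flow past a sphere bifurcates at a Reynolds number of about $210$, see \cite{natarajan}. The rigorous theory provides generic finiteness of the solution set \cite{galdi07} and bifurcation theorems under spectral hypotheses \cite{galdineustupa}. To our knowledge these hypotheses have not been verified for any body, and it has remained open whether \eqref{e:NS} has two solutions for some $K$ and $U$. The classical examples of Velte \cite{velte} and Yudovich \cite{yudovich} are driven by moving walls or by a body force, and they start from an explicit flow. For \eqref{e:NS} no explicit flow is available, and little is known about the solutions at high Reynolds number.

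In shape optimization it has proved useful to replace the non-fluid region by a porous medium. This idea is due to Borrvall and Petersson \cite{borrvall}. Garcke and Hecht \cite{garckehecht} applied it to the stationary Navier--Stokes equations and studied the limit in which the medium becomes solid; see also \cite{ghhk,hks}. The obstacle thereby becomes a coefficient in the equation, which can be chosen with great freedom. In \cite{garckehecht} non-uniqueness of the state is a difficulty, and it is excluded by a smallness assumption. Here we use the freedom in the coefficient to produce non-uniqueness.

The main result is Theorem~\ref{t:main}: for every finite group $G$ of orthogonal maps fixing $\b e$ there are a $G$-invariant obstacle and a speed $U$ for which \eqref{e:NS} has $|G|$ different solutions. We proceed as follows:
\begin{itemize}
\item In Section~\ref{s:formulation} we formulate the porous medium problem
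\[
-\Delta\b u+\b u\cdot\nabla\b u+M\b u+\nabla p=\b0,\quad\div\b u=0\quad\text{in }\R^3,
\]
where $M$ is a nearly isotropic matrix field which may be infinite.
\item In Section~\ref{s:chamber} we construct a chamber with two nondegenerate stationary flows. Its rotating wall is imitated by porous fins at rest.
\item In Section~\ref{s:collector} we construct a porous lens, the collector, which turns the total drag into a pressure difference between two narrow cones. This will work for every outer flow, however irregular.
\item In Section~\ref{s:controlled} we place $|G|$ copies of the chamber between the cones. We add an artificial feedback force, which holds one chamber near the first flow and the others near the second, and we derive a priori estimates.
\item In Section~\ref{s:limit} we pass from the medium to a solid obstacle. A fixed point argument, with $U$ as one of the unknowns, yields a solution for which the feedback vanishes. This solution has no symmetry, so its images under $G$ are all different.
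\end{itemize}
Several ingredients are adapted from earlier work. The swirl $r^{-3}\b e_\theta$ in Lemma~\ref{l:chamber} is that of Yudovich \cite{yudovich}, and the genericity argument follows Saut and Temam \cite{sauttemam}. The feedback is of the type used in data assimilation \cite{aot}. The collector is a nonlinear use of the reciprocal theorem, compare \cite{stone}. Lemma~\ref{l:decay} is a Saint-Venant estimate in the manner of Ladyzhenskaya and Solonnikov \cite{ls}, and the approximation of a medium by small particles goes back to Allaire \cite{allaire}.

\section{The porous medium problem}

\subsection{Problem formulation}\label{s:formulation}

Vector fields are written in boldface, and $B_t$ is the ball of radius $t$ about the origin. We set $b(\b u,\b v,\b w):=\int(\b u\cdot\nabla\b v)\cdot\b w\dx$. By $\b V(O)$ we denote the solenoidal fields in $\b H^1_0(O)$, extended by zero. We fix the symmetry group.
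\begin{itemize}
\item[\textbf{(A1)}] $G$ is a finite group of orthogonal maps fixing $\b e$, with $|G|\ge2$. It acts on fields by $(g\cdot\b u)(x)=g\b u(g^{-1}x)$. We choose an open wedge $W$ along the $x_3$-axis, possibly a half-space, whose images under $G$ are disjoint and cover $\R^3$ up to a null set.
\end{itemize}
A \emph{medium} is a function $M$ with the following properties.
\begin{itemize}
\item[\textbf{(A2)}] $M$ is measurable, has compact support and fulfills $M(gx)=gM(x)g^T$ for $g\in G$. At each point either $M=\infty$, and the point is called \emph{solid}, or $M$ is a symmetric matrix whose extreme eigenvalues fulfill $0\le\overline m\le\frac54\underline m$.
\end{itemize}
The dissipation of a medium is
\[
\cE(\b u):=\int_{\R^3}|\nabla\b u|^2+M\b u\cdot\b u\dx,
\]
which is understood to be infinite unless $\b u=\b0$ a.e.\ on the solid set. An \emph{obstacle} $K$ is either a smooth compact body or a finite union of disjoint flat closed discs. Its dissipation is $\cE(\b u):=\int|\nabla\b u|^2\dx$ if $\b u$ vanishes on $K$, for discs in the sense of traces, and $\cE(\b u):=\infty$ otherwise. Media and obstacles are both called \emph{designs}, and $a$ denotes the bilinear form belonging to $\cE$.

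A \emph{flow of speed $U$} is a solenoidal $\b u\in\b H^1_{loc}(\R^3)$ with $\b u-U\b e\in\b L^6(\R^3)$ and $\cE(\b u)<\infty$. A \emph{test field} is a flow with compact support. A flow is a \emph{solution} if $a(\b u,\b v)+b(\b u,\b u,\b v)=0$ for all test fields $\b v$. For a smooth body these are the Leray solutions. They are smooth and solve \eqref{e:NS} classically, see \cite[Chapter X]{galdi}.

We recall two results of Bogovskii and of Hopf, see \cite[Sections III.3, III.4, IX.4]{galdi}.

\begin{lem}\label{l:tools}
\begin{enumerate}
\item[(i)] Let $O$ be a bounded domain with the cone property and let $f\in L^2(O)$ have mean zero. There is $\b c\in\b H^1_0(O)$ with $\div\b c=f$ and $\|\nabla\b c\|_{L^2}\le C\|f\|_{L^2}$, and $\b c\in\b C_c^\infty(O)$ if $f\in C_c^\infty(O)$. If $O$ is star-shaped with respect to a ball, $C$ depends only on the ratio of the two diameters. Consequently the smooth solenoidal fields with compact support are dense in $\b V(O)$. If $O$ is Lipschitz, every $\b H^{1/2}$ boundary datum with zero flux has a solenoidal extension in $\b H^1(O)$.
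\item[(ii)] On a smooth bounded domain $O$, smooth boundary data with zero flux through each boundary component have, for each $\epsilon>0$, a solenoidal extension $\b h\in\b H^1(O)$ with $|b(\b v,\b h,\b v)|\le\epsilon\|\nabla\b v\|_{L^2}^2$ for all $\b v\in\b V(O)$.
\end{enumerate}
\end{lem}

The following observation guides the construction. If $M\b z=\nabla\phi$ in some region, then for solenoidal $\b u$ the friction term $\int M\b u\cdot\b z\dx$ reduces to a boundary flux. It does not see the rest of $\b u$, even if $M$ and $\b u$ are very large.

\subsection{A chamber with two solutions}\label{s:chamber}

Let $T\Subset T'\Subset W\cap B_{1/2}$ be open solid tori, obtained by rotating two concentric discs about an axis. In this subsection $(r,\theta,x_3)$ are cylindrical coordinates for that axis. Given a matrix field $M_0$ we write $a_0(\b u,\b v):=\int\nabla\b u:\nabla\b v+M_0\b u\cdot\b v\dx$.

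\begin{lem}\label{l:chamber}
There are $\lambda>0$ and a symmetric matrix field $M_0\in C^2(\overline T)$ with $0<\overline m<\frac54\underline m$ such that the problem
\begin{equation}\label{e:chamber}
\b u-\lambda r^{-3}\b e_\theta\in\b V(T),\qquad a_0(\b u,\b v)+b(\b u,\b u,\b v)=0\quad\forall\b v\in\b V(T)
\end{equation}
has two solutions $\b u^1\ne\b u^2$ at which the linearization is invertible.
\end{lem}

\begin{proof}
\begin{itemize}
\item\textit{1st step:} Let $\mathcal M$ be the set of smooth axisymmetric $M_0$ with $0<\overline m<\frac54\underline m$ and $M_0\b e_\theta=8r^{-2}\b e_\theta$. It contains $8r^{-2}I$. For $\b u_0:=\lambda r^{-3}\b e_\theta$ we have $\Delta\b u_0=8r^{-2}\b u_0$, and $\b u_0\cdot\nabla\b u_0$ is a gradient. So $\b u_0$ solves \eqref{e:chamber} for all $\lambda$ and all $M_0\in\mathcal M$. For axisymmetric $\b w$ one computes
\[
\b u_0\cdot\nabla\b w+\b w\cdot\nabla\b u_0=-2\lambda r^{-4}(w_\theta\b e_r+w_r\b e_\theta).
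\]
On the space $\b V_0$ of axisymmetric fields in $\b V(T)$ the linearization is therefore the symmetric form $a_0-\lambda\beta$, where $\beta(\b w,\b w)=4\int r^{-4}w_rw_\theta\dx$. The form $\beta$ is compact and takes positive values. Let $1/\lambda_0$ be its largest eigenvalue with respect to $a_0$.

\item\textit{2nd step:} Choose $M_0\in\mathcal M$ such that this eigenvalue has the least possible multiplicity. We claim that it is simple. Let $N$ be a smooth axisymmetric field of symmetric matrices with $N\b e_\theta=\b0$. The perturbation $M_0+\epsilon N$ cannot split the eigenvalue. By first order perturbation theory, the form $\int N\b w\cdot\tilde{\b w}\dx$ is thus a multiple of $a_0$ on the eigenspace. Suppose that $\b w_1,\b w_2$ are orthonormal eigenfields, with meridional parts $\b w_1',\b w_2'$. Since $N$ is arbitrary we get, pointwise,
\[
\b w_1'\otimes\b w_1'=\b w_2'\otimes\b w_2',\qquad\b w_1'\otimes\b w_2'+\b w_2'\otimes\b w_1'=0.
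\]
Hence $\b w_1'=\b0$, which contradicts $\beta(\b w_1,\b w_1)>0$.

\item\textit{3rd step:} With the scalar product $a_0$, problem \eqref{e:chamber} is an equation of Leray--Schauder type in $\b V(T)$. Its linearization at $\b u_0$ is $I+\lambda S$, where $S$ is compact and commutes with rotations. Fix $\lambda$ slightly larger than $\lambda_0$. Then $I+\lambda S$ is invertible and has exactly one negative eigenvalue on $\b V_0$. The complement $\b V_0^\perp$ is invariant. The generalized eigenspaces in $\b V_0^\perp$ for real eigenvalues have even dimension, because the rotations act on them without fixed vectors. Thus $\b u_0$ has index $-1$. This solution and its index persist under small perturbations of $M_0$ in $C^2(\overline T)$. By Leray's a priori bound, which follows from Lemma~\ref{l:tools}(ii), the total degree is $1$. So there is a second solution for each such $M_0$.

\item\textit{4th step:} It remains to choose the perturbation, no longer axisymmetric, such that all solutions are nondegenerate. By the parametric Sard--Smale theorem \cite{sauttemam} it suffices that the derivative of the equation with respect to $(\b u,M_0)$ is onto at every solution. Its range is closed. If $\b y\in\b V(T)$ annihilates the range, then $\b u\otimes\b y+\b y\otimes\b u=0$, so $\b y$ vanishes on the nonempty open set $\{\b u\ne\b0\}$. Moreover $\b y$ solves
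\[
-\Delta\b y-\b u\cdot\nabla\b y+(\nabla\b u)^T\b y+M_0\b y+\nabla p=\b0.
\]
Taking the curl, we see that $Y=(\b y,\curl\b y)$ fulfills $|\Delta Y|\le C(|Y|+|\nabla Y|)$ locally. Unique continuation \cite{aronszajn} gives $\b y=\b0$.\qedhere
\end{itemize}
\end{proof}

Let $\b\eta=\eta(r,x_3)\b e_\theta\in\b C_c^\infty(T')$ with $\eta\ge0$ and $\eta=\lambda r^{-3}$ on $\overline T$. Let $\Omega$ and $\Omega'$ be the unions of the images of $T$ and $T'$ under $G$. We transport $M_0$ and $\b\eta$ by the group and set $M_0=0$ outside $\Omega$. The target state is
\[
\b u^*:=\b u^1\text{ in }T,\qquad\b u^*:=g\cdot\b u^2\text{ in }gT\text{ for }g\ne\mathrm{id},\qquad\b u^*:=\b\eta\text{ in }\Omega'\setminus\Omega.
\]
Let $\cL:\b V(\Omega)\to\b V(\Omega)'$ be the linearization at $\b u^*$, and let $\|\cdot\|$ be the norm of $\b L^2(\Omega')$. Fix $\mu>0$ so large that
\begin{equation}\label{e:mu}
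\big(\|\nabla\b u^*\|+\|\nabla\b\eta\|+1\big)\|\b v\|_{L^4(\Omega')}^2\le\tfrac18\big(\|\nabla\b v\|^2+\mu\|\b v\|^2\big)\quad\forall\b v\in\b H^1(\Omega').
\end{equation}
Then $\cK\b\xi:=\mu(\cL+\mu)^{-1}(\b\xi|_\Omega)$ is a compact operator on $\b L^2(\Omega')$. Since $\cL$ is injective, $I-\cK$ is invertible. We define the Newton map
\[
\cN(\b\xi,\b w):=\b\xi-(I-\cK)^{-1}(\b\xi-\b w)=\b w-\cK(I-\cK)^{-1}(\b\xi-\b w).
\]
We have $\cN(\b\xi,\b w)=\b\xi$ if and only if $\b w=\b\xi$. The second formula shows that $\cN(\b\xi_j,\b w_j)$ converges strongly if $\b\xi_j$ converges weakly and $\b w_j$ converges strongly.

Next we replace the moving wall by fins. Let $\Sigma$ be the open annulus which is the cross-section of $T'\setminus\overline T$. For $n\ge3$ put $\theta_j=2\pi j/n$. The circles $\partial T\cap\{\theta=\theta_j\}$ have capacity zero. So there is a smooth function $0\le\chi\le1$ of arbitrarily small $H^1(T')$-norm which equals one near these circles, is $2\pi/n$-periodic in $\theta$, and is independent of $\theta$ near each $\theta_j$. In each sector $T'\cap\{\theta_j<\theta<\theta_{j+1}\}$ the divergence of $(1-\chi)\b\eta$ has compact support and mean zero. We remove it by Lemma~\ref{l:tools}(i) and transport the result by $G$. This yields a solenoidal $\b z_n\in\b C_c^\infty(\Omega')$ and $\delta_n\in(0,\pi/n)$ with $\|\b z_n-\b\eta\|_{H^1}\le1/n$ and
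\[
\b z_n=f_n(r,x_3)\b e_\theta\quad\text{in }T'\cap\{|\theta-\theta_j|\le\delta_n\}.
\]
Here $f_n\ge0$ vanishes near $\partial\Sigma$, and we may assume $f_n\not\equiv0$ in $\Sigma$. The \emph{fins} are the sets $\overline\Sigma\times\{|\theta-\theta_j|\le\delta_n\}$ and their images under $G$. Let $\Omega_n\supset\Omega$ be the Lipschitz set obtained by removing the fins from $\Omega'$. For a field $\b u$ we put
\[
\b w(\b u):=\b u\text{ in }\Omega_n,\qquad\b w(\b u):=\b\eta\text{ in }\Omega'\setminus\Omega_n.
\]

\begin{lem}\label{l:fins}
There are $0<\rho<\frac12\|\b u^1-\b u^2\|_{L^2(T)}$ and $n$ with the following property. If $\|\b\xi-\b u^*\|\le\rho$ and $\b u\in\b z_n+\b V(\Omega_n)$ fulfills
\begin{equation}\label{e:fins}
a_0(\b u,\b v)+b(\b u,\b u,\b v)=\mu\int_{\Omega_n}(\b\xi-\b u)\cdot\b v\dx\quad\forall\b v\in\b V(\Omega_n),
\end{equation}
then $\|\cN(\b\xi,\b w(\b u))-\b u^*\|<\rho$.
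\end{lem}

\begin{proof}
First let $\b u\in\b\eta+\b V(\Omega)$ solve \eqref{e:fins} with $\Omega$ in place of $\Omega_n$. Then $\b y=\b u-\b u^*$ fulfills $(\cL+\mu)\b y=\mu(\b\xi-\b u^*)-b(\b y,\b y,\cdot)$. Testing with $\b y$ and using \eqref{e:mu} gives $\|\nabla\b y\|\le C\|\b\xi-\b u^*\|$. Hence $\b y=\cK(\b\xi-\b u^*)+O(\rho^2)$, and so $\|\cN(\b\xi,\b u)-\b u^*\|\le C\rho^2$. We fix $\rho$ with $C\rho^2<\rho$ and $2\rho<\|\b u^1-\b u^2\|_{L^2(T)}$.

Suppose that the claim fails for all large $n$, with counterexamples $(\b\xi_n,\b u_n)$. Testing \eqref{e:fins} with $\b y_n=\b u_n-\b z_n$ and using \eqref{e:mu}, we see that $\b y_n$ is bounded in $\b V(\Omega')$. Since $\b y_n$ vanishes on the fins, Poincar\'e's inequality in $\theta$ gives $\|\b y_n\|_{L^2(\Omega'\setminus\Omega)}\le C/n$. Along a subsequence, $\b\xi_n\rightharpoonup\b\xi$ and $\b w(\b u_n)\to\b u\in\b\eta+\b V(\Omega)$ in $\b L^2(\Omega')$. As $\b V(\Omega)\subset\b V(\Omega_n)$, the limit solves the problem considered above. The continuity of $\cN$ gives a contradiction.
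\end{proof}

From now on $\rho$ and $n$ are fixed.

\subsection{The collector}\label{s:collector}

Now $r$ denotes the distance from the $x_3$-axis. For a small $h>0$ we put
\[
\sigma:=1-r^2,\qquad\zeta:=|x_3|,\qquad L:=\{\zeta<h\sigma\},\qquad\tau:=\zeta/(h\sigma).
\]
The lens $L$ has a front face in $\{x_3<0\}$ and a rear face in $\{x_3>0\}$. They meet at the rim $\{r=1,x_3=0\}$, and $s$ denotes the distance from the rim. Fix a smooth nondecreasing function $\Theta$ with $\Theta(x)=\log x$ for $x\le\frac12$ and $\Theta(x)=0$ for $x\ge1$. For $\gamma\in(0,1)$ and large $\ell$ we set
\[
s_1:=\ell^{-5/2},\qquad\chi(s):=\exp\big(\gamma\Theta(s/s_1)\big).
\]
Then $s^k|\chi^{(k)}|\le C\gamma\chi$ for $k=1,2,3$.

\begin{lem}\label{l:collector}
Let $0<\kappa\le\frac1{10}$. There are $h>0$ and a partition of $L$ into a porous part $L^p$ and a solid part $L^s$, such that $L^s$ contains a ball and the front and rear halves of $L^p$ touch only at the rim and at the origin. For small $\gamma$ and large $\ell$ there are an axisymmetric solenoidal field $\b z^0\in\b H^1_{loc}(\R^3\setminus\{0\})$ and, on $L^p$, an axisymmetric function $\phi^0$ and matrix field $M^0$ with the following properties. The constants are independent of $\gamma$ and $\ell$.
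\begin{enumerate}
\item[(i)] $\b z^0=\b0$ in $L^s$, and $\b z^0=\b z^e+\b z^c$. Here $\b z^e=\b e$ for $s\ge s_1$ and $\|\nabla\b z^e\|_{L^2}\le C\gamma^{1/2}$, while $\b z^c$ vanishes outside $L\cap\{\tau\le\frac34\}$.
\item[(ii)] For $|x|\ge h/16$ we have $|\nabla\b z^e|+|\nabla\b z^c|\le C\chi(s)/s$, and in $L^p$ also $|\nabla^2\b z^c|\le Cs^{-2}$.
\item[(iii)] $M^0\b z^0=\nabla\phi^0$ and $\overline m\le\frac54\underline m$. For $|x|\ge h/16$ we have $\underline m\ge cs^{-9/10}$ and $|\phi^0|\le C$. The function $\phi^0$ is odd in $x_3$, vanishes on both faces, and is locally Lipschitz up to the boundary except at the rim and the origin.
\item[(iv)] In $B_{h/16}$ the set $L^p$ is the double cone $\{r<\kappa\zeta\}$. There $\b z^0$ is radial and homogeneous of degree $-2$, with flux $\pi$, and $M^0=\alpha I$ with $\alpha$ homogeneous of degree one. Both are independent of $\gamma$ and $\ell$. The quantity $\alpha\operatorname{dist}(x,\{r=\kappa\zeta\})/|x|^2$ lies between two positive constants whose ratio is bounded independently of $\kappa$. In the front cone $\phi^0=c_0(1+\log(h/|x|))$ with $c_0>0$.
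\end{enumerate}
\end{lem}

\begin{proof}
To a stream function $\psi(r,x_3)$ belongs the solenoidal field $\b Z[\psi]:=r^{-1}(\partial_3\psi\,\b e_r-\partial_r\psi\,\b e)$. In particular $\b Z[\sigma/2]=\b e$. Our stream functions are even in $x_3$, so it suffices to work in the front half. All angles below will be made smaller than $\frac1{30}$.
\begin{itemize}
\item\textit{1st step: streamlines.} Let $g$ be smooth with $g=0$ on $[0,\frac12]$, $g=1$ on $[\frac34,\infty)$ and $g'>0$ in between. Let $m(x,y)$ be a smoothed maximum. That is, its partial derivatives are nonnegative with sum one, $0\le m-\max\le\frac1{16}$, and $m=\max$ for $|x-y|\ge\frac1{16}$. In $L$ we define
\begin{gather*}
F_1:=(\tau-\tfrac14)\sqrt\sigma,\qquad F_2:=1-\frac{r^2}{\kappa^2\zeta^2},\\
F:=g(\tau)\sqrt\sigma+(1-g(\tau))\,m(F_1,F_2).
\end{gather*}
Put $L^p:=\{F>0\}$, $\psi:=\frac12F_+^2$ in $L$ and $\psi:=\sigma/2$ outside $L$.

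For $\tau\le\frac34$ and $r>0$ we have $m(F_1,F_2)<\sqrt\sigma$. Indeed, $F_1$ and $F_2$ are both smaller than $\sqrt\sigma$, and $|F_1-F_2|<\frac1{16}$ forces $r\le2\kappa h$ and $m\le\frac58$. As $F_1$ and $F_2$ increase with $\zeta$, we get $\partial_\zeta F>0$ for $\tau<\frac34$, $r>0$. For $\tau\ge\frac34$ we have $F=\sqrt\sigma$. So $F$ has no critical point off the axis. Near the axis, $F=1-r^2F_3$ with a smooth positive function $F_3(r^2,\zeta)$. Hence $\b Z[\psi]$ is smooth and nonzero in $L^p$. In $B_{h/16}$ we have $F_+=(F_2)_+$. For $r\ge2\kappa h$ we have
\[
\psi=\tfrac12\sigma\Gamma(\tau),\qquad\Gamma:=\big(g+(1-g)(\tau-\tfrac14)\big)_+^2,
\]
where $\Gamma'>0$ on $(\frac14,\frac34)$.

\item\textit{2nd step: a potential in the interior.} In the meridian half-plane, the direction field of $\nabla F$ extends smoothly to the axis and is normal to it. Start at a point of $\overline{L^p}$ other than the rim and the origin, and follow this field. On the face it points into $L$. The trajectory avoids the rim, because $F$ increases along it. It avoids the origin, because in $B_{h/16}$ the trajectories are arcs $|x|=\mathrm{const}$. So it reaches the axis, at a height $\zeta^*(x)\in(0,h]$. The function $\zeta^*$ is smooth, its gradient does not vanish, and it is orthogonal to $\nabla F$. Thus
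\[
\phi_1:=1+\log(h/\zeta^*)\ge1
\]
has a nonzero gradient parallel to $\b Z[\psi]$. The two point the same way on the axis, and hence everywhere. Away from the origin $\phi_1$ is bounded.

\item\textit{3rd step: a potential near the face and the rim.} Let $\epsilon=\frac1{10}$. Choose $\tau_1\in(\frac12,\frac34)$ with $\Gamma'\le h^2\Gamma$ on $[\tau_1,1]$. Define a nonincreasing Lipschitz function $k$ by
\[
k=1-\tau\text{ on }[\tau_1,1],\qquad k'/k=-4\epsilon h^2\Gamma/\Gamma'\text{ on }(\tfrac14,\tau_1),\qquad k'=0\text{ on }(0,\tfrac14).
\]
The frame $\b E_1=-\b e_r$, $\b E_2=\nabla\zeta-h\tau\nabla\sigma$ is orthonormal up to $O(h)$. In this frame
\[
\nabla\big(\tfrac12\sigma\Gamma\big)=\Big(r\Gamma,\frac{\Gamma'}{2h}\Big),\qquad\nabla(\sigma^\epsilon k)=\sigma^{\epsilon-1}\Big(2r\epsilon k,\frac{k'}h\Big).
\]
For $\frac14<\tau<\tau_1$ and $r=1$ these pairs are orthogonal. For $\tau>\tau_1$ and $r$ near one, both $\b Z[\psi]$ and $\nabla(\sigma^\epsilon k)$ make an angle $O(h)$ with $\b e$. The same holds for $\tau>\frac34$ and all $r$. So if $h$ and $\sigma_*$ are small, $\nabla(\sigma^\epsilon k)$ makes a small angle with $\b Z[\psi]$ in the part of $L^p$ where $\sigma<\sigma_*$ or $\tau>\frac34$. Choose $c_0>0$ so small that $\{\sigma^\epsilon k<c_0\}$ lies in that part, and put
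\[
\phi_2:=\min\{\sigma^\epsilon k,c_0\},\qquad\phi^0:=\phi_1\phi_2.
\]
Then $\phi^0=0$ on the face. Each nonzero term of $\nabla\phi^0=\phi_1\nabla\phi_2+\phi_2\nabla\phi_1$ makes a small angle with $\b Z[\psi]$. Where $\phi_2<c_0$, in particular near the rim, the first term has length at least $c\sigma^{\epsilon-1}$. Elsewhere the second term has length at least $c$. Hence $|\nabla\phi^0|\ge cs^{-9/10}$.

\item\textit{4th step: the cut-off and the medium.} The field $\b Z[\psi]$ is not in $\b H^1$ at the rim. We therefore define
\[
\b z^0:=\b Z[\chi\psi],\qquad\b z^e:=\b Z[\chi\sigma/2].
\]
Differentiation gives (ii) and $|\nabla\b z^e|\le C\gamma\chi/s$. Since $\int_0^{s_1}\chi^2s^{-1}\,\mathrm ds\le C/\gamma$, we obtain (i). Near the rim $\psi\le Cs|\nabla\psi|$ in $L^p$. So $\b z^0$ is bounded there, and it makes an angle $O(\gamma)$ with $\b Z[\psi]$. For small $\gamma$, the angle $\vartheta$ between $\b z^0$ and $\nabla\phi^0$ thus fulfills $\tan\vartheta\le\frac19$. Write $\nabla\phi^0=\alpha\b z^0+\b y$ with $\b y\perp\b z^0$, and put
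\[
M^0:=\alpha I+\frac{\b y\otimes\b z^0+\b z^0\otimes\b y}{|\b z^0|^2}.
\]
Its eigenvalues are $\alpha$ and $\alpha(1\pm\tan\vartheta)$, and (iii) follows. In the cone we have $\zeta^*=|x|$, $\phi_2=c_0$, $\b y=\b0$ and $|\b z^0|=2F_2|x|\kappa^{-2}\zeta^{-3}$. This gives (iv).\qedhere
\end{itemize}
\end{proof}

\section{The controlled problem}\label{s:controlled}

\subsection{Problem formulation}

We assemble a medium $M$, together with a comparison field $\b z$ and a potential $\phi$. They depend on three large parameters $A$, $\Lambda$ and $\ell$, which will be chosen in this order. The constants $\kappa$ and $\gamma$ are fixed beforehand, in Lemma~\ref{l:decay} and Theorem~\ref{t:medium}. Put
\[
\Phi:=|G|\,n\int_\Sigma f_n\,\mathrm dr\,\mathrm dx_3,\qquad c_n:=\Phi/\pi.
\]

Outside $B_1$ we use the enlarged collector. We set $\b z(x):=c_n\ell^{-2}\b z^0(x/\ell)$, and $M(x):=A\ell M^0(x/\ell)$ in $\ell L^p$. The set $\ell L^s$ is solid, and $M=0$ outside $\ell L$. In the cones, that is, for $1<|x|<t_0:=h\ell/16$, both $M$ and $\b z$ are independent of $\ell$. There $\b z$ has flux $\Phi$ and $M\ge cA|x|$.

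Inside $B_1$ there are three kinds of regions, and the rest of $B_1$ is solid.
\begin{itemize}
\item In the chambers $\Omega_n$ we put $M:=M_0$ and $\b z:=\b z_n$.
\item The \emph{plugs} are the parts of the fins where $f_n>0$ and $\delta_n/2<|\theta-\theta_j|\le\delta_n$. There $\b z:=\b z_n$ and $M:=2\Lambda(\delta_nrf_n)^{-1}I$, in the coordinates of the chamber. So $M\b z=\nabla(2\Lambda\theta/\delta_n)$ and $M\ge c\Lambda$.
\item The \emph{manifolds} $P^-$ and $P^+$ are $G$-invariant connected Lipschitz domains, in which $M:=AI$. The set $P^-$ joins the front cone to the inner faces of the plugs with $\theta>\theta_j$. The set $P^+$ joins the inner faces of the other plugs to the rear cone. Each consists of flat pockets inside the fins and of thin pipes, which leave the fins through their outer edges. Their closures are disjoint from each other and from $\overline{\Omega_n}$. By the choice of $\Phi$ the fluxes match, so Lemma~\ref{l:tools}(i) provides a solenoidal extension $\b z$ in $P^\pm$.
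\end{itemize}
On the solid set $\b z=\b0$. Thus $\b z\in\b H^1_{loc}(\R^3)$ is solenoidal, and in $B_{t_0}$ it does not depend on $A$, $\Lambda$ or $\ell$. The function $M$ fulfills \textbf{(A2)}.

In the front half of $\ell L^p\setminus B_1$ let $\phi:=Ac_n\phi^0(\cdot/\ell)$. On the unit sphere this equals $\Pi:=Ac_nc_0(1+\log(h\ell))$. We continue $\phi$ by the constants $\Pi$ in $P^-$, $\Pi+\Lambda$ in $\Omega_n$ and $\Pi+2\Lambda$ in $P^+$, and linearly in $\theta$ in the plugs. In the rear half we put $\phi:=R+Ac_n\phi^0(\cdot/\ell)$, where
\[
R:=2\Pi+2\Lambda.
\]
Then $M\b z=\nabla\phi$ in the plugs and in $\ell L^p\setminus B_1$. Away from the rim, $\phi$ extends across the solid walls as a Lipschitz function.

Let $\b d$ be a smooth solenoidal field with compact support and $\b d=\b e$ in $B_2$, and let $\b d_\ell:=\b d(\cdot/\ell)$. For any flow we define the normalized flux, the drag and a control quantity by
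\begin{gather*}
q(\b u):=-\frac1\Phi\int_{\{r<-\kappa x_3,\ 1<|x|<2\}}\b u\cdot\frac x{|x|}\dx,\\
\cD(\b u):=b(\b u,\b d_\ell,\b u)-\int\nabla\b u:\nabla\b d_\ell\dx,\qquad\mathcal C(\b u):=\max\big\{|q(\b u)|,\ \ell^{-21/10}\cD(\b u)\big\}.
\end{gather*}
They are continuous under weak convergence in $\b H^1_{loc}$. A flow of $M$ has flux $\Phi q(\b u)$ through every section of the cones and through both faces of the lens. So the divergence theorem gives
\begin{equation}\label{e:flux}
\int_{\rm plugs}M\b u\cdot\b z\dx=2\Lambda\Phi q(\b u),\qquad\int_{{\rm plugs}\,\cup\,(\ell L^p\setminus B_1)}M\b u\cdot\b z\dx=R\Phi q(\b u).
\end{equation}
To justify this at the rim we cut off at distance $\delta$. As $\phi$ is bounded, the error is at most $C\|\b u\|_{L^2(\{s<\delta\})}\to0$. Applied to $\b z$ with monotone convergence, the argument first shows that \eqref{e:flux} holds for $\b u=\b z$ with $q=1$, so that $\cE(\b z)<\infty$. For general $\b u$ we can then use dominated convergence.

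\begin{defi}\label{d:controlled}
Consider any design supported in $B_{2\ell}$. A \emph{controlled flow} is a triple $(\b u,U,\b\xi)$, where $\b u$ is a flow of speed $U\in[0,\ell^2]$ and $\|\b\xi-\b u^*\|\le\rho$, such that
\begin{gather}
a(\b u,\b v)+b(\b u,\b u,\b v)=\mu\int_{\Omega_n}(\b\xi-\b u)\cdot\b v\dx\quad\text{for all test fields }\b v,\label{e:C1}\\
\cE(\b u)\le U\cD(\b u)+\mu\int_{\Omega_n}(\b\xi-\b u)\cdot\b u\dx,\label{e:C2}\\
\mathcal C(\b u)\le1\text{ if }U>0,\qquad\mathcal C(\b u)\ge1\text{ if }U<\ell^2.\label{e:C3}
\end{gather}
The design is \emph{selective} if $\|\cN(\b\xi,\b w(\b u))-\b u^*\|<\rho$ for all its controlled flows.
\end{defi}

The last term in \eqref{e:C2} is at most $C_\mu:=\frac\mu4(\|\b u^*\|+\rho)^2$. By \eqref{e:C3}, the controlled flows of all designs therefore obey
\begin{equation}\label{e:bound}
\cE(\b u)\le\ell^{41/10}+C_\mu.
\end{equation}

\subsection{A priori estimates in the porous medium}

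The flow outside the lens is unknown and may be violent. The next lemma shows that the cones shield the chambers from it. For a controlled flow of $M$ we write $q=q(\b u)$, $\b v:=\b u-q\b z$ and
\[
E(t):=\int_{B_t}|\nabla\b v|^2+M\b v\cdot\b v\dx+\mu\int_{\Omega_n}|\b v|^2\dx,\qquad1\le t\le t_0.
\]

\begin{lem}\label{l:decay}
There is an absolute constant $\kappa>0$ with the following property. Let $A\ge A_0$, $\Lambda\ge\Lambda_0$ and $\ell\ge\ell_0(A,\Lambda)$. If a controlled flow of $M$ fulfills $|q|\le1$ and $\cE(\b u)\le K_0\ell^{16/5}$, then
\[
E(t)\le Ct^{16/5}\qquad\text{for }1\le t\le t_0.
\]
The constant $C$ depends on $A$ and $K_0$, but not on $\Lambda$ or $\ell$.
\end{lem}

\begin{proof}
Let $t\ge1$ and $t':=(1+\kappa)t\le t_0$, and put $\delta E:=E(t')-E(t)$. The cones meet $B_{t'}\setminus B_t$ in two cells of size $\kappa t$. They are star-shaped with respect to balls of comparable size, uniformly in $\kappa$. Let $\omega$ be a radial cut-off with $\omega=1$ in $B_t$, $\omega=0$ outside $B_{t'}$ and $|\nabla\omega|\le2/(\kappa t)$. Since $\b v$ has zero flux, $\b v\cdot\nabla\omega$ has mean zero in each cell. Let $\b c$ be the field given by Lemma~\ref{l:tools}(i) for this function, and put $\b y:=\omega\b v-\b c$.

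In the cells, $M$ is comparable to $\alpha_t\kappa t/\operatorname{dist}(x,\text{wall})$, where $\alpha_t=cAt$. The inequalities of Hardy and Poincar\'e give
\[
\int M\b c\cdot\b c\dx\le C_1\alpha_t(\kappa t)^2\|\nabla\b c\|_{L^2}^2\le C_1\alpha_t\int_{\rm cells}|\b v|^2\dx\le C_1\,\delta E.
\]
Here and below $C_1$ denotes absolute constants. As $\b v$ vanishes on the wall, we also have $\int_{\rm cells}|\nabla\b y|^2\dx\le C_1\delta E$. So $\b y$ is a test field. We insert it in \eqref{e:C1}, write $\b u=\b v+q\b z$, and estimate four groups of terms.
\begin{itemize}
\item The terms linear in $\b v$ fulfill
\[
a(\b v,\b y)+\mu\int_{\Omega_n}\b v\cdot\b y\dx\ge E(t)-C_1\delta E.
\]
\item The terms without $\b v$ are $qa(\b z,\b y)+q^2b(\b z,\b z,\b y)-\mu\int_{\Omega_n}(\b\xi-q\b z)\cdot\b y\dx$. Since $\int\nabla\phi\cdot\b y\dx=0$, the cones and the plugs do not contribute to $\int M\b z\cdot\b y\dx$. Moreover $\nabla\b z\in L^2$ and $\b z\in L^4$ in $B_{t_0}$, uniformly in $\ell$. So these terms are bounded by $C\|\nabla\b y\|_{L^2}\le\frac14E(t)+\delta E+C$, with $C$ independent of $\Lambda$ and $\ell$.
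\item The term $qb(\b v,\b z,\b y)$ is absorbed by the friction. In the cones $|\nabla\b z|\le C|x|^{-3}$ and $M\ge cA|x|$. In the plugs $\nabla\b z$ is bounded and $M\ge c\Lambda$. In $P^\pm$ we use $\|\b v\|_{L^4}^2\le\epsilon\|\nabla\b v\|_{L^2}^2+C_\epsilon\|\b v\|_{L^2}^2$ and $M=AI$. In $\Omega_n$ we use \eqref{e:mu}, noting that $M\ge\mu$ in $\Omega'\setminus\Omega_n$. If $A_0$ and $\Lambda_0$ are large, the total is at most $\frac14E(t)+\delta E$.
\item The remaining term lives in the cells:
\[
b(\b u,\b v,\b y)=-\frac12\int|\b v|^2\b u\cdot\nabla\omega\dx+b(\b u,\b c,\b v).
\]
With norms taken over the cells, it is bounded by
\[
\frac C{\kappa t}\Big(\|\b v\|_{L^3}^3+\|\b v\|_{L^4}^2\|\b v\|_{L^2}+\|\b z\|_{L^\infty}\|\b v\|_{L^2}^2\Big).
\]
The first two products are at most $C\|\b v\|_{L^2}^{3/2}\|\nabla\b v\|_{L^2}^{3/2}$ by interpolation, and $\|\b v\|_{L^2}^2\le C\delta E/(At)$. For large $A_0$ we get the bound $Ct^{-7/4}(\delta E)^{3/2}+\delta E$.
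\end{itemize}
Altogether
\begin{equation}\label{e:recursion}
E(t)\le C_1\,\delta E+Ct^{-7/4}(\delta E)^{3/2}+C.
\end{equation}
With this $C_1$ let $\vartheta:=(C_1+1)/(C_1+2)$, and fix $\kappa\le\frac1{10}$ such that $\vartheta(1+\kappa)^{16/5}<1$.

By \eqref{e:flux} the dissipation of $\b z$ in $B_{t_0}$ is at most $R\Phi+C$. So for $\ell\ge\ell_0(A,\Lambda)$ we have $E(t_0)\le K_1t_0^{16/5}$, with $K_1$ independent of $\Lambda$ and $\ell$. Suppose that $E(t')\le K_1t'^{16/5}$. Since $\frac85<\frac74$, the middle term in \eqref{e:recursion} is at most $\delta E$ once $t$ exceeds a constant $t_*$. Then
\[
E(t)\le\vartheta E(t')+C\le K_1t^{16/5},
\]
after enlarging $t_*$. The claim follows by induction along the radii $t_0(1+\kappa)^{-j}\ge t_*$ and by the monotonicity of $E$.
\end{proof}

\begin{thm}\label{t:medium}
The parameters can be chosen such that $M$ is selective.
\end{thm}

\begin{proof}
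Fix $A=A_0$. Let $\Lambda$ be large and let $\ell$ be large depending on $\Lambda$. Consider a controlled flow, and write $\cE$, $\cD$, $q$ for its values. The constants $C$ are independent of $\Lambda$ and $\ell$.
\begin{itemize}
\item\textit{1st step: the control is active.} The flow vanishes on a ball of radius $c\ell$, so Sobolev's inequality gives
\begin{equation}\label{e:U}
U\le C_0(\cE/\ell)^{1/2},
\end{equation}
where $C_0$ depends only on $L^s$. By \eqref{e:flux} and the Cauchy--Schwarz inequality, $2\Lambda\Phi q^2\le\cE$.

Suppose that $U=0$ or $\cD\le0$. Then $\cE\le C_\mu$ by \eqref{e:C2}, hence $|q|<1$ and $U<\ell^2$. If $U=0$ we also have
\[
|\cD|\le\|\b u\|_{L^6}^2\|\nabla\b d_\ell\|_{L^{3/2}}+\|\nabla\b u\|_{L^2}\|\nabla\b d_\ell\|_{L^2}\le C\ell.
\]
In both cases $\mathcal C(\b u)<1$, which contradicts \eqref{e:C3}. So $U>0$, $\cD>0$ and $\mathcal C(\b u)\le1$. From \eqref{e:C2} and \eqref{e:U} we get
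\begin{equation}\label{e:ED}
\cE^{1/2}\le C_0\ell^{-1/2}\cD+C_\mu^{1/2}.
\end{equation}
Hence $\cE\le C\ell^{16/5}$ and $U\le C\ell^{11/10}<\ell^2$. Therefore $\mathcal C(\b u)=1$, and Lemma~\ref{l:decay} applies.

\item\textit{2nd step: the drag drives the flux.} We test \eqref{e:C1} with $\b z+c_n\ell^{-2}(\b d_\ell-\b e)$. The feedback term and the friction in $P^\pm\cup\Omega$ are bounded by Lemma~\ref{l:decay}. With \eqref{e:flux} we obtain
\begin{equation}\label{e:reciprocal}
\big|c_n\ell^{-2}\cD-R\Phi q\big|\le\Big|\int\nabla\b u:\nabla\b z\dx\Big|+|b(\b u,\b z,\b u)|+C.
\end{equation}
Outside $B_1$ we split $\b z$ as in Lemma~\ref{l:collector}(i), and we keep the names $\b z^e$, $\b z^c$ and $s$ for the rescaled objects. Put $s_0:=\ell^{-8/3}$. Let $\omega$ be a smooth cut-off which vanishes in $B_1\cup\{s\le s_0\}$ and equals one outside $B_2\cup\{s\le2s_0\}$. Since $\b u$ vanishes on the solid and $\b z^c$ vanishes near the faces,
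\[
\int\omega\,\nabla\b u:\nabla\b z^c\dx=-\int_{\ell L^p}\b u\cdot\div(\omega\nabla\b z^c)\dx.
\]

The contribution of $B_2$ to the right side of \eqref{e:reciprocal} is bounded. On a shell $B_{2t}\setminus B_t$ within the cones, Lemma~\ref{l:decay} and $M\ge ct$ give $\int|\b u|^2\dx\le Ct^{11/5}$. As $|\nabla\b z|\le Ct^{-3}$ and $|\div(\omega\nabla\b z^c)|\le Ct^{-4}$ there, the shell contributes at most $C(t^{-4/5}+t^{-7/5})$. So the whole of $B_{t_0}$ contributes at most $C$.

Outside $B_{t_0}$ we return to the coordinates of Section~\ref{s:collector}. Put $\hat{\b u}(x):=\ell\b u(\ell x)$ and $Y:=\ell\cE\le C\ell^{21/5}$. Then
\[
\int|\nabla\hat{\b u}|^2\dx\le Y,\qquad\ell^3\int_{L^p\setminus B_{h/16}}s^{-9/10}|\hat{\b u}|^2\dx\le CY.
\]
Each remaining term is $c_n\ell^{-2}$ times the corresponding term for $\hat{\b u}$ and $\b z^0$. By Lemma~\ref{l:collector} the viscous terms are bounded by
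\begin{align*}
\|\nabla\hat{\b u}\|_{L^2}\|\nabla\b z^e\|_{L^2}&\le C_2\gamma^{1/2}Y^{1/2},\\
\|\nabla\hat{\b u}\|_{L^2}\|\nabla\b z^c\|_{L^2(\{s<2s_0\})}&\le C_\gamma(s_0/s_1)^\gamma Y^{1/2}=C_\gamma\ell^{-\gamma/6}Y^{1/2},\\
C\int_{(L^p\setminus B_{h/16})\cap\{s>s_0\}}s^{-2}|\hat{\b u}|\dx&\le C\big(\ell^{-3}s_0^{-11/10}Y\big)^{1/2}=C\ell^{-1/30}Y^{1/2},
\end{align*}
where $C_2$ is the constant of Lemma~\ref{l:collector}(i). The inertial term is bounded by
\begin{align*}
C\int_{(L^p\setminus B_{h/16})\cap\{s>s_1\}}s^{-1}|\hat{\b u}|^2\dx&\le C\ell^{-3}s_1^{-1/10}Y\le C\ell^{-13/20}Y^{1/2},\\
C\int_{\{s<s_1\}}s^{-1}|\hat{\b u}|^2\dx&\le Cs_1^{9/10}Y\le C\ell^{-3/20}Y^{1/2}.
\end{align*}
In the last line we used H\"older's inequality and the imbedding $H^1\hookrightarrow L^{40}$ in each meridian half-plane. We also used $\|\hat{\b u}\|_{H^1(B_2)}^2\le CY$, which holds because $\hat{\b u}$ vanishes on a fixed ball.

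The constants $C_0$ and $C_2$ depend only on $\kappa$. We fix $\gamma$ such that $C_0C_2\gamma^{1/2}\le\frac14$. For large $\ell$ the five terms add up to at most $Y^{1/2}/(2C_0)$. Now \eqref{e:ED} and \eqref{e:reciprocal} yield
\[
0<\tfrac12c_n\ell^{-2}\cD\le R\Phi q+C.
\]
Recall that $R$ is of order $\log\ell$ for fixed $\Lambda$. Since $|q|\le1$, it follows that $\cD<\ell^{21/10}$ for large $\ell$. So $\mathcal C(\b u)=1$ means $|q|=1$. The same inequality excludes $q=-1$. Hence $q=1$.

\item\textit{3rd step: the stiff limit.} Suppose that $M$ is not selective for a sequence $\Lambda_j\to\infty$, with $\ell_j$ as large as required above. Let $(\b u_j,U_j,\b\xi_j)$ be controlled flows with $\|\cN(\b\xi_j,\b w(\b u_j))-\b u^*\|\ge\rho$. By Lemma~\ref{l:decay}, $\b u_j-\b z$ is bounded in $\b H^1(B_1)$, and its $L^2$-norm over the plugs is $O(\Lambda_j^{-1/2})$. Along a subsequence $\b u_j\rightharpoonup\b u$ in $\b H^1(B_1)$ and $\b\xi_j\rightharpoonup\b\xi$. The field $\b u-\b z$ vanishes on the plugs and on the solid, which together surround $\Omega_n$. So $\b u|_{\Omega_n}\in\b z_n+\b V(\Omega_n)$. Passing to the limit in \eqref{e:C1} for $\b v\in\b V(\Omega_n)$ gives \eqref{e:fins}. This contradicts Lemma~\ref{l:fins}.\qedhere
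\end{itemize}
\end{proof}

From now on all parameters are fixed, and so is the meaning of Definition~\ref{d:controlled}.

\section{The limit to a solid obstacle}\label{s:limit}

We can now state the main result.

\begin{thm}\label{t:main}
Let $G$ fulfill \textbf{(A1)}. There are a $G$-invariant smooth body $K\subset\R^3$, diffeomorphic to a closed ball, a speed $U>0$, and a Leray solution $\b u$ of \eqref{e:NS}, such that the solutions $g\cdot\b u$, $g\in G$, are pairwise different.
\end{thm}

Taking for $G$ the rotations by multiples of $2\pi/N$, or the group generated by one reflection, we obtain:

\begin{cor}
For every $N$ there are a smooth body, diffeomorphic to a ball, and a speed for which \eqref{e:NS} has at least $N$ Leray solutions. There is also a mirror symmetric such body, with the stream parallel to the mirror plane, which has a stationary flow that is not mirror symmetric.
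\end{cor}

We prepare the proof by two lemmas.

\begin{lem}\label{l:fixed}
If a smooth body $K\subset B_{2\ell}$ with connected complement is selective, then it has a solution $\b u$ of some speed $U>0$ with $\|\b w(\b u)-\b u^*\|\le\rho$.
\end{lem}

\begin{proof}
Let $O:=B_{R'}\setminus K$, where $R'$ is so large that $\b d_\ell$ is supported in $B_{R'}$. By Lemma~\ref{l:tools}(ii) there is a solenoidal $\b h$ with $\b h=\b0$ on $K$, $\b h=\b e$ outside $B_{R'}$ and $\ell^2|b(\b v,\b h,\b v)|\le\frac12\|\nabla\b v\|_{L^2}^2$ on $\b V(O)$. Let $\tilde{\b y}\in\b V(O)$, $U\in[0,\ell^2]$ and $\|\b\xi-\b u^*\|\le\rho$ be given. We seek $\b u=U\b h+\b y$, $\b y\in\b V(O)$, such that for all $\b v\in\b V(O)$
\[
\int\nabla\b u:\nabla\b v\dx+b(U\b h+\tilde{\b y},\b y,\b v)+Ub(\b u,\b h,\b v)=\mu\int_{\Omega_n}(\b\xi-\b u)\cdot\b v\dx.
\]
This linear problem is coercive. It has a unique solution, and $\b y$ lies in a ball of $\b V(O)$ which does not depend on the data. Let $P_1$ be the nearest point projection onto $[0,\ell^2]$, and $P_2$ the one onto $\{\|\b\xi-\b u^*\|\le\rho\}$. The map
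\[
(\tilde{\b y},U,\b\xi)\mapsto\Big(\b y,\ P_1\big(U+1-\mathcal C(\b u)\big),\ P_2\,\cN(\b\xi,\b w(\b u))\Big)
\]
sends a bounded closed convex set into itself and is weakly sequentially continuous. By Schauder's theorem it has a fixed point.

At the fixed point \eqref{e:C1} holds for $\b v\in\b V(O)$, and \eqref{e:C3} holds as well. Testing with $\b u-U(\b e-\b d_\ell)$ gives equality in \eqref{e:C2}. So \eqref{e:bound} holds uniformly in $R'$. Letting $R'\to\infty$ along a subsequence, we obtain a controlled flow with $\b\xi=P_2\cN(\b\xi,\b w(\b u))$. As $K$ is selective, $P_2$ can be omitted. Hence $\b\xi=\b w(\b u)$, the feedback term vanishes, and $\b u$ is a solution.

If $U=0$, then \eqref{e:C2} gives $\b u=\b0$, in contradiction to \eqref{e:C3}. So $U>0$.
\end{proof}

\begin{lem}\label{l:stable}
Let $\cE_j$ and $\cE$ belong to designs supported in $B_{2\ell}$. Assume the following whenever $\b u_j$ are flows with bounded speeds and bounded $\cE_j(\b u_j)$, and $\b u_j\rightharpoonup\b u$ in $\b H^1_{loc}$.
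\begin{enumerate}
\item[(a)] $\cE(\b u)\le\liminf\cE_j(\b u_j)$.
\item[(b)] For each $\b v$ in a dense set of test fields of $\cE$ there are test fields $\b v_j$ of $\cE_j$, supported in a common ball, with $\b v_j\rightharpoonup\b v$ in $\b H^1$ and $a_j(\b u_j,\b v_j)\to a(\b u,\b v)$.
\end{enumerate}
Here density refers to convergence with respect to $\cE$, with supports in a common ball. If $\cE$ is selective, then so is $\cE_j$ for large $j$.
\end{lem}

\begin{proof}
Otherwise there are controlled flows $(\b u_j,U_j,\b\xi_j)$ which violate the inequality in Definition~\ref{d:controlled}. By \eqref{e:bound} a subsequence converges weakly. The fields $\b u_j$ and $\b v_j$ converge strongly in $\b L^4_{loc}$, so (b) gives \eqref{e:C1} for the limit. Condition \eqref{e:C2} follows from (a), and \eqref{e:C3} from the continuity of $\mathcal C$. The limit is thus a controlled flow for $\cE$. By the continuity of $\cN$ it violates the inequality too.
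\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We start from the selective medium $M$ of Theorem~\ref{t:medium} and apply Lemma~\ref{l:stable} four times.
\begin{itemize}
\item\textit{1st step: bounded media.} Put $M_j:=jI$ on the solid set and $M_j:=\min\{1,j/\overline m\}M$ elsewhere. Then (a) follows from Fatou's lemma. For (b) take $\b v_j=\b v$, which vanishes on the solid set. Off that set, $M_j^{1/2}\b u_j\rightharpoonup M^{1/2}\b u$ and $M_j^{1/2}\b v\to M^{1/2}\b v$ in $L^2$. So there is a bounded selective medium.

\item\textit{2nd step: piecewise constant media.} We replace this medium by its averages over the cubes of a fine grid whose closures lie in $W$, and by zero in the rest of $W$. Then we extend by symmetry. The eigenvalue condition in \textbf{(A2)} is convex, so it is preserved. The new media are uniformly bounded and converge in $L^2$, which gives (a) and (b). Hence we may assume that $M$ is constant on finitely many cubes in $W$ and on their images, and zero elsewhere.

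\item\textit{3rd step: discs.} Consider the unit disc with normal $\b n$ and a constant vector $\b k$. The infimum of the Dirichlet integral among compactly supported solenoidal fields with trace $\b k$ on the disc is $\mathcal R(\b n)\b k\cdot\b k$, where
\[
\mathcal R(\b n)=\tfrac{32}3\big(I+\tfrac12\b n\otimes\b n\big).
\]
These are the classical Stokes resistances $16$ and $32/3$ of a disc, see \cite[Chapter 5]{happel}. By \textbf{(A2)}, each eigenvalue of $M$ is at least $\frac27\operatorname{tr}M$. Hence on each cube $M=\sum_{k=1}^3m_k\mathcal R(\b n_k)$, with $m_k\ge0$ and orthonormal eigenvectors $\b n_k$.

Subdivide the cubes into small cubes of side comparable to $\epsilon$. In each small cube $Q$ choose three disjoint balls of radius $c\epsilon$. At their centres place discs with normals $\b n_k$ and radii $m_k|Q|$, and do this $G$-invariantly. We index the discs by $i$, with centres $x_i$, radii $r_i$, normals $\b n_i$, balls $B^i$ and cubes $Q_i$.

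For a smooth solenoidal $\b f$, let $\b W_i[\b f]\in\b V(B^i)$ minimize the Dirichlet integral among the fields with trace $\b f$ on the disc. Cutting off a vector potential of $\b f$ shows
\[
\|\nabla\b W_i[\b f]\|_{L^2}\le Cr_i^{1/2}\sup_{|x-x_i|\le2r_i}\big(|\b f|+r_i|\nabla\b f|\big).
\]
For constant vectors, scaling and $\epsilon/r_i\to\infty$ give
\[
\int\nabla\b W_i[\b k]:\nabla\b W_i[\b k']\dx=r_i\big(\mathcal R(\b n_i)\b k\cdot\b k'+o(1)|\b k||\b k'|\big).
\]

Let $\b v$ be smooth and solenoidal, with $\nabla\b v$ compactly supported. Put $\b v_\epsilon:=\b v-\sum_i\b W_i[\b v]$. This field vanishes on the discs. Since $\sum_ir_i\le C$, the difference $\b v_\epsilon-\b v$ is bounded in $\b H^1$, and it tends to zero in $\b L^2$ by Poincar\'e's inequality.

Let $\b u_\epsilon\rightharpoonup\b u$ be as in Lemma~\ref{l:stable}. Let $\bar{\b u}_i$ be the Stokes solution in $B^i$ with the boundary values of $\b u_\epsilon$. The field $\b W_i[\b v]$ is orthogonal to $\bar{\b u}_i$ in the Dirichlet product. It is also orthogonal to $\b u_\epsilon-\bar{\b u}_i+\b W_i[\bar{\b u}_i]$, which vanishes on the disc and on $\partial B^i$. Therefore
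\[
\int\nabla\b u_\epsilon:\nabla\b v_\epsilon\dx=\int\nabla\b u_\epsilon:\nabla\b v\dx+\sum_i\int\nabla\b W_i[\bar{\b u}_i]:\nabla\b W_i[\b v]\dx.
\]
Let $\b k_i$ be the mean of $\b u_\epsilon$ over $Q_i$. Near $x_i$ the interior estimates for the Stokes system give
\[
|\bar{\b u}_i-\b k_i|+\epsilon|\nabla\bar{\b u}_i|\le C\epsilon^{-1/2}\|\nabla\b u_\epsilon\|_{L^2(Q_i)}.
\]
So the sum equals $\sum_ir_i\mathcal R(\b n_i)\b k_i\cdot\b v(x_i)+o(1)$, and this converges to $\int M\b u\cdot\b v\dx$. This proves (b).

The same computation with $\b v_\epsilon$ in place of $\b u_\epsilon$ shows $\int|\nabla\b v_\epsilon|^2\dx\to\cE(\b v)$. Hence
\[
\liminf\int|\nabla\b u_\epsilon|^2\dx\ge2a(\b u,\b v)-\cE(\b v).
\]
Every flow $\b u$ of the bounded medium $M$ can be approximated by such fields $\b v$ with respect to $\cE$, and (a) follows. So some $G$-invariant finite union of discs, none of which meets the boundary of $W$, is selective.

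\item\textit{4th step: a smooth body.} Join the discs in $W$ to a chain by disjoint polygonal arcs in $W\cap B_{2\ell}$, and join the chain to the origin by one more arc. Each arc meets the discs only at its ends, and transversally. Together with the images under $G$ we obtain a tree $K_\infty$ of discs and arcs. Thickening the discs and arcs and rounding the corners gives $G$-invariant smooth bodies $K_j$, diffeomorphic to a closed ball, which decrease to $K_\infty$.

Condition (a) holds by the weak continuity of traces. The arcs have capacity zero, and the complement of $K_\infty$ in a large ball is a domain with the cone property. By Lemma~\ref{l:tools}(i), the test fields vanishing near $K_\infty$ are therefore dense among the test fields for the discs. For them (b) holds with $\b v_j=\b v$. Hence $K:=K_j$ is selective for some $j$.

\item\textit{5th step: conclusion.} Lemma~\ref{l:fixed} gives $U>0$ and a solution $\b u$ with $\|\b w(\b u)-\b u^*\|\le\rho$. Since $K$ and $\b e$ are $G$-invariant, every $g\cdot\b u$ is a solution with the same speed. Suppose that $g\cdot\b u=\b u$ for some $g\ne\mathrm{id}$. Then
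\[
\|\b u^1-\b u^2\|_{L^2(T)}\le\|\b u^1-\b u\|_{L^2(T)}+\|\b u-g\cdot\b u^2\|_{L^2(gT)}\le2\rho,
\]
in contradiction to the choice of $\rho$. So the fields $g\cdot\b u$ are pairwise different.\qedhere
\end{itemize}
\end{proof}

\section{Concluding remarks}

We have shown that a uniform stream past a smooth rigid body at rest does not determine the stationary flow, and that no bound on the number of solutions holds for all bodies. The porous medium entered at two places. It allowed us to imitate a moving wall by material at rest, and to convert the drag exactly into a pressure difference. Because of the second property, the only information needed on the outer flow was the energy inequality and the lower bound \eqref{e:U} for the dissipation.

The construction does not give an explicit Reynolds number. The speed $U$ is produced by the fixed point argument, and we do not prove non-uniqueness on an interval of speeds. Nor do we address the stability of the solutions. The body is a ball only in the sense of differential topology and is far from convex. Non-uniqueness for the sphere, or for any convex obstacle, is not settled by our argument.

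\end{document}
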